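\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\asdim}{asdim}
\newcommand{\Z}{\mathbb{Z}}

\title{Weakly Modular Graphs and Asymptotic Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We prove that every weakly modular graph of bounded degree has
  finite asymptotic dimension.  The same holds for the larger class of
  \emph{meshed} graphs, with a bound depending only on the degree.
  The diameters of the covering sets can be made almost linear in the
  scale, so these graphs have Hilbert space compression $1$.  It
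  follows that every finitely generated group acting properly on such
  a graph has finite asymptotic dimension.  The proof uses no convexity
  of balls, no Helly property and no bicombing.  It rests on a way of
  keeping time along a geodesic with boundedly many clocks.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Asymptotic dimension is Gromov's large scale version of covering
dimension \cite{Gromov}.  A metric space $X$ has \emph{asymptotic
  dimension} less than $N$ if, for every $s$, it has a cover by
uniformly bounded sets such that each subset of diameter at most $s$
meets at most $N$ of them \cite{BD}.  A finitely generated group of
finite asymptotic dimension satisfies the coarse Baum--Connes and
Novikov conjectures \cite{Yu,HR,Higson}, so one would like to know
which notions of nonpositive curvature force finiteness.  In this paper
we show that weak modularity does.

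\emph{Weakly modular graphs} are defined by two conditions on distance
functions, recalled in Section~\ref{sec:cores}.  Chalopin, Chepoi,
Hirai and Osajda developed them as a common framework for
combinatorial nonpositive curvature \cite{CCHO}.  They include Helly
graphs and the $1$-skeleta of $\mathrm{CAT}(0)$ cube complexes, of
systolic complexes \cite{JS} and of quadric complexes
\cite{HodaQuadric}.  Each of these subclasses has its own contractible
higher dimensional skeleton, which in the quadric case is the flag
bisimplicial completion of Hoda \cite{HodaBisimplicial}.  That complex
is finite dimensional when the degree is bounded.  For a general weakly
modular graph of bounded degree we know of no canonical finite
dimensional complex of this kind.  Our aim is to prove, directly from
the metric, that these graphs are nevertheless finite dimensional in
the large.

\subsection{Summary of Results}

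A connected graph is \emph{meshed} if, for all vertices $u,v,w$ with
$d(v,w)=2$, some common neighbour $x$ of $v$ and $w$ satisfies
\[ 2d(u,x) \le d(u,v)+d(u,w). \]
Weakly modular graphs are meshed.  So are the basis graphs of
matroids, which need not be weakly modular \cite{CCHO,CCK}.

\begin{mainthm}[Corollary~\ref{cor:asdim}]
  \label{mthm:asdim}
  Let $X$ be a meshed graph in which every vertex has degree at most
  $\Delta$, where $\Delta \ge 2$.  Then $\asdim X < 2^{5\Delta^3}$.
  In particular, every weakly modular graph of bounded degree has
  finite asymptotic dimension.
\end{mainthm}

The bound must depend on $\Delta$, since the grid $\Z^m$ is weakly
modular and has asymptotic dimension $m$.  The proof also controls the
sizes of the covering sets.

\begin{mainthm}[Theorem~\ref{thm:main} and
  Corollary~\ref{cor:compression}]
  \label{mthm:control}
  Let $X$ be a meshed graph of bounded degree and let
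  $\varepsilon>0$.  There are constants $N$ and $C$ such that, for
  every $s \ge 1$, the vertices of $X$ can be partitioned into sets of
  diameter at most $Cs^{1+\varepsilon}$ with each subset of diameter at
  most $s$ meeting at most $N$ parts.  Consequently $X$ has Hilbert
  space compression $1$.
\end{mainthm}

\begin{mainthm}[Theorem~\ref{thm:groups}]
  \label{mthm:groups}
  Let $G$ be a finitely generated group acting with finite vertex
  stabilizers on a meshed graph of bounded degree.  Then $G$ has
  finite asymptotic dimension.
\end{mainthm}

By the local-to-global theorem of \cite{CCHO}, this applies to the
fundamental group of the triangle-square complex of any finite graph
satisfying two conditions that involve only distances at most $3$.
Quadric, systolic and Helly groups are special cases.  Others are
listed in Corollary~\ref{cor:examples}.

The earlier results closest to ours treat subclasses whose intervals
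are well understood.  Wright bounded the asymptotic dimension of a
$\mathrm{CAT}(0)$ cube complex by its dimension \cite{Wright}, and
Arzhantseva, Niblo, Wright and Zhang gave another proof of finiteness
using nets in intervals \cite{ANWZ}.  Hoda and Osajda proved the weaker
Property~A for $2$-dimensional systolic complexes by passing to quadric
complexes with flat intervals \cite{HO}.  Blufstein, Chepoi, Gui and
Osajda proved Property~A for uniformly locally finite fit systolic
complexes \cite{BCGOfit} and finite Assouad--Nagata dimension for
systolic complexes with almost flat intervals \cite{BCGO}.  We make no
assumption on intervals.

The method is as follows.  Given a vertex $y$, we walk from a base
vertex towards $y$ and stop a bounded distance short of it.  We want
nearby vertices $y$ to give few stopping points.  We take the
lexicographically least route among those that lead geodesically to
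every vertex of a large ball about $y$.  Either this route is
insensitive to the radius of the ball, and we follow it to the end, or
it has a stretch along which it gradually ceases to lead to the whole
ball.  In the second case we move the base vertex to a point of this
stretch and begin again with a larger ball.  The main difficulty is to
choose that point consistently, because the stretch may be arbitrarily
long and arbitrarily far from $y$.  We solve it by showing that every
geodesic carries $\Delta$ clocks, one of which always runs at a
suitable speed.  The lemma that bounds the number of clocks also bounds
the number of times that the base vertex moves.

Several ingredients have antecedents.  Lemma~\ref{lem:descent} is the
standard way of using the meshed condition; compare \cite{BC}.
Lemma~\ref{lem:record} is a relative of the finiteness of cone types
\cite{NS}.  The priorities that define our clocks are modelled on those
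used by Safra and Piterman to determinize $\omega$-automata
\cite{Safra,Piterman}, and they play a role similar to that of Wright's
controlled colourings \cite{Wright}.  Nested families of sets indexed
by a radius are used as in \cite{ANWZ}.

We do not obtain linear control in Theorem~\ref{mthm:control}, which
would give finite Assouad--Nagata dimension.  Our covers depend on a
base vertex, so they do not provide a finite dimensional classifying
space.  We have not tried to optimize the bound in
Theorem~\ref{mthm:asdim}.

\subsection{Structure of the Paper}

In Section~\ref{sec:cores} we review meshed graphs and show that the
intervals from a base vertex to all vertices of a ball have a common
point near that ball.  In Section~\ref{sec:clocks} we construct the
clocks and prove an elementary rounding lemma.  We use these in
Section~\ref{sec:cuts} to carry out a single move of the base vertex.
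In Section~\ref{sec:asdim} we iterate this move to prove the main
theorems, and then turn to groups.

\section{Meshed Graphs and Cores}
\label{sec:cores}

Graphs are simplicial and connected.  We identify a graph with its
vertex set, equipped with the path metric $d$.  The \emph{ball}
$B_r(y)$ is the set of vertices at distance at most $r$ from $y$.  The
\emph{excess} of $u$ between $p$ and $z$ is
\[ e(p,u,z) = d(p,u)+d(u,z)-d(p,z). \]
It is a nonnegative integer and is symmetric in $p$ and $z$.  The
\emph{interval} $I(p,z)$ is the set of $u$ with $e(p,u,z)=0$.

We will use two facts that hold in any graph.  The first is
\begin{equation}
  \label{eq:between}
  u \in I(p,w) \text{ and } w \in I(p,z)
  \quad\Longleftrightarrow\quad
  u \in I(p,z) \text{ and } w \in I(u,z).
\end{equation}
Indeed, both sides say that $d(p,u)+d(u,w)+d(w,z)=d(p,z)$.  The second
is that moving towards $p$ never increases an excess:
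\begin{equation}
  \label{eq:monotone}
  u' \in I(p,u) \quad\Longrightarrow\quad
  e(p,u,z)-e(p,u',z) = e(u',u,z) \ge 0.
\end{equation}

A graph is \emph{weakly modular} if the following hold for every vertex
$u$ and every $k \ge 1$.
\begin{itemize}
\item \emph{Triangle condition.}  Any two adjacent vertices at distance
  $k$ from $u$ have a common neighbour at distance $k-1$ from $u$.
\item \emph{Quadrangle condition.}  If two distinct nonadjacent
  vertices at distance $k$ from $u$ have a common neighbour at distance
  $k+1$ from $u$, then they have one at distance $k-1$ from $u$.
\end{itemize}
The next fact is well known \cite{CCHO,CCK}.  We include its short
proof.

\begin{prop}
  \label{prop:wm}
  Weakly modular graphs are meshed.
\end{prop}
\begin{proof}
  Write $|x|=d(u,x)$.  Let $d(v,w)=2$ with $|v| \le |w|$, and let $x$
  be a common neighbour of $v$ and $w$.  If $|w|=|v|+2$ or
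  $|x| \le |v|$ then $x$ is as required.  So assume that
  $|w| \le |v|+1 = |x|$.  We look for a common neighbour $x'$ with
  $|x'| \le |v|$.  If $|w|=|v|$ then the quadrangle condition gives
  one.

  Suppose $|w|=|v|+1$.  By the triangle condition, $x$ and $w$ have a
  common neighbour $a$ with $|a|=|v|$, and $a \ne v$.  If $a$ is
  adjacent to $v$ then take $x'=a$.  Otherwise the quadrangle condition
  gives a common neighbour $b$ of $a$ and $v$ with $|b|=|v|-1$.  Then
  $d(w,b)=d(w,v)=2$, so the triangle condition based at $w$ gives a
  vertex $x'$ adjacent to $v$, $b$ and $w$.  We have
  $|x'| \le |b|+1=|v|$.
\end{proof}

\emph{From now until the end of Section~\ref{sec:cuts}, $X$ is a meshed
  graph in which every vertex has degree at most $\Delta$, where
  $\Delta \ge 2$.}  The meshed condition enters only through the
following lemma.

\begin{lem}
  \label{lem:descent}
  If $e(p,u,z)>0$ then $u$ has a neighbour $u' \in I(p,u)$ with
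  $d(u',z) \le d(u,z)$.  In particular, $e(p,u',z)<e(p,u,z)$.
\end{lem}
\begin{proof}
  We use induction on $d(p,u)$, which is positive.  Let $x$ be a
  neighbour of $u$ in $I(p,u)$.  If $d(x,z) \le d(u,z)$ then we are
  done.  Otherwise $d(x,z)=d(u,z)+1$ and $e(p,x,z)=e(p,u,z)>0$.  By
  induction $x$ has a neighbour $w \in I(p,x)$ with
  $d(w,z) \le d(u,z)+1$.  Since $d(p,w)=d(p,u)-2$, we have $d(u,w)=2$
  and every common neighbour of $u$ and $w$ lies in $I(p,u)$.  As $X$
  is meshed, some common neighbour $u'$ satisfies
  $2d(u',z) \le 2d(u,z)+1$.  Hence $d(u',z) \le d(u,z)$.
\end{proof}

\begin{lem}
  \label{lem:meet}
  Let $p$ and $u$ be vertices and let $Z$ be a finite set of vertices.
  There is a vertex $u' \in I(p,u)$ that lies in $I(p,z)$ for every
  $z \in Z$ and satisfies $d(u,u') \le \sum_{z \in Z} e(p,u,z)$.
\end{lem}
\begin{proof}
  While the sum is positive, apply Lemma~\ref{lem:descent} to one of
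  its positive terms and replace $u$ by the resulting neighbour.  That
  term decreases and, by \eqref{eq:monotone}, no other term increases.
\end{proof}

For vertices $p$ and $y$ and an integer $j \ge 0$, the \emph{core}
$C_j(p,y)$ is defined by
\[ C_j(p,y) = \bigcap_{z \in B_j(y)} I(p,z). \]
It contains $p$ and is contained in $I(p,y)$.  By \eqref{eq:between},
if it contains $u$ then it contains $I(p,u)$.  Thus a geodesic issuing
from $p$ never returns to a core based at $p$ after leaving it.  Cores
of nearby vertices are interleaved:
\begin{equation}
  \label{eq:interleave}
  j' \ge j+d(y,y') \quad\Longrightarrow\quad
  C_{j'}(p,y') \subseteq C_j(p,y).
\end{equation}

\begin{prop}
  \label{prop:core}
  The core $C_j(p,y)$ contains a vertex at distance at most
  $4\Delta j$ from $y$.
\end{prop}
\begin{proof}
  Let $u$ be any vertex and let $Z$ be the set of its neighbours in
  $I(p,u)$.  Then $|Z| \le \Delta$ and $e(p,u,w)=2$ for each $w \in Z$.
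  By Lemma~\ref{lem:meet} there is a vertex $u^* \in I(p,u)$ with
  $d(u,u^*) \le 2\Delta$ that lies in $I(p,w)$ for all $w \in Z$.

  Let $z$ be any vertex.  If $e(p,u,z)=0$ then $e(p,u^*,z)=0$.
  Otherwise Lemma~\ref{lem:descent} gives $w \in Z$ with
  $e(p,w,z)<e(p,u,z)$, and $e(p,u^*,z) \le e(p,w,z)$ by
  \eqref{eq:monotone}.  So passing from $u$ to $u^*$ decreases every
  positive excess at once.  For $z \in B_j(y)$ we have
  $e(p,y,z) \le 2d(y,z) \le 2j$.  Starting at $y$ and applying
  $u \mapsto u^*$ a total of $2j$ times, we therefore arrive in
  $C_j(p,y)$.
\end{proof}

\section{Clocks on Geodesics}
\label{sec:clocks}

Let $\gamma \colon \{0,\ldots,T\} \to X$ be a geodesic with
$\gamma(0)=p$.  We refer to the arguments of $\gamma$ as \emph{times}.
For a vertex $z$, put $e_z(t)=e(p,\gamma(t),z)$.  By
\eqref{eq:monotone},
\begin{equation}
  \label{eq:increment}
  e_z(t)-e_z(a) = e(\gamma(a),\gamma(t),z) \ge 0
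  \qquad \text{for $a \le t$.}
\end{equation}
We say that $z$ \emph{jumps} at time $t \ge 1$ if $e_z(t)>e_z(t-1)$.
Since $e_z(0)=0$, the vertex $z$ jumps at most $e_z(T)$ times.

If $z$ jumps at some time in $[1,t]$, let $\ell_z(t)$ be the last such
time.  The \emph{record} at time $t$ is the set
\[ \Pi(t) = \{ \ell_z(t) : \text{$z \in X$ jumps at some time in
    $[1,t]$} \}, \]
which we regard as a list in increasing order.  The list $\Pi(0)$ is
empty.  The vertex $p$ jumps at every time, so $t \in \Pi(t)$ for
$t \ge 1$.  If $\ell_z(t)<t$ then $\ell_z(t)=\ell_z(t-1)$.  Hence
$\Pi(t)$ is obtained from $\Pi(t-1)$ by deleting some entries, possibly
none, and appending $t$.

\begin{lem}
  \label{lem:record}
  The record $\Pi(t)$ has at most $\Delta$ entries.
\end{lem}
\begin{proof}
  Let $m=\gamma(t)$ and let $a=\ell_z(t)$.  It suffices to find a
  neighbour $w$ of $m$ with $\ell_w(t)=a$.  By \eqref{eq:increment},
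  \[ e(\gamma(a),m,z)=0 \qquad\text{and}\qquad e(\gamma(a-1),m,z)>0. \]
  Lemma~\ref{lem:descent}, with $z$ as base vertex, gives a neighbour
  $w \in I(z,m)$ of $m$ such that
  $d(w,\gamma(a-1)) \le d(m,\gamma(a-1))$.  This inequality implies
  $e(\gamma(a-1),m,w)>0$.  On the other hand, $m \in I(\gamma(a),z)$
  and $w \in I(m,z)$, so $e(\gamma(a),m,w)=0$ by \eqref{eq:between}.
  By \eqref{eq:increment} again, $\ell_w(t)=a$.
\end{proof}

The \emph{priority} $r(t)$ of a time $t \ge 1$ is one more than the
length of the longest common initial segment of the lists $\Pi(t-1)$
and $\Pi(t)$.  The last entry of $\Pi(t)$ does not occur in
$\Pi(t-1)$, so $1 \le r(t) \le \Delta$.  For $1 \le \rho \le \Delta$,
the $\rho$th \emph{clock} of $\gamma$ is the function
\[ \varphi_\rho(t) = \bigl| \{ t' : 1 \le t' \le t,\ r(t')=\rho \}
  \bigr|. \]
It is essential that $r(t)$ and $\varphi_\rho(t)$ depend only on the
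restriction of $\gamma$ to $[0,t]$.

\begin{rmk}
  Let $\gamma$ be a geodesic in the grid $\Z^2$.  Once steps in both
  directions have occurred, the record consists of the times of the
  last horizontal step and of the last vertical step.  From then on the
  first clock counts turns and the second counts steps straight ahead.
\end{rmk}

The next lemma says that, as long as the lower clocks stand still, a
clock cannot run much faster than the jumps of a given vertex.

\begin{lem}
  \label{lem:clock}
  Let $1 \le t_0 \le t_1 \le T$.  Suppose that $r(t) \ge \rho$ for all
  $t \in [t_0,t_1]$ and that $z$ jumps at time $t_0$.  Then
  \[ \varphi_\rho(t_1)-\varphi_\rho(t_0) \le \Delta\, e_z(t_1). \]
\end{lem}
\begin{proof}
  The lists $\Pi(t)$ with $t_0-1 \le t \le t_1$ all have the same first
  $\rho-1$ entries, and these entries are less than $t_0$.  For
  $t \in [t_0,t_1]$, let $k(t)$ be the position of $\ell_z(t)$ in
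  $\Pi(t)$.  Since $\ell_z(t) \ge t_0$, we have
  $\rho \le k(t) \le \Delta$.

  Let $t \in (t_0,t_1]$ be a time at which $z$ does not jump.  Then
  $\ell_z(t)=\ell_z(t-1)$, and so $k(t) \le k(t-1)$.  Suppose moreover
  that $r(t)=\rho$.  The list $\Pi(t-1)$ has a $\rho$th entry, because
  $k(t-1) \ge \rho$, and this entry must be deleted at time $t$.  It
  cannot be $\ell_z(t-1)$, which survives, so it precedes
  $\ell_z(t-1)$.  Hence $k(t)<k(t-1)$.

  Thus each jump of $z$ in $[t_0,t_1]$ is followed by at most
  $\Delta-1$ times of priority $\rho$ before the next jump occurs or
  the interval ends.  Counting also the jumps themselves, of which
  there are at most $e_z(t_1)$, we obtain the bound.
\end{proof}

We will need to choose a reading of a clock from a range in a way that
is stable under perturbation.  Two integer valued functions $h$ and
$h'$ on $\{0,\ldots,D\}$ are \emph{$s$-interleaved} if
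$h(j+s) \le h'(j)$ and $h'(j+s) \le h(j)$ for $0 \le j \le D-s$.

\begin{lem}
  \label{lem:round}
  Let $s$, $\lambda$ and $L$ be positive integers and let
  $D=2(L+1)\lambda s$.  Let $\mathcal{H}$ be the set of nonincreasing
  functions $h \colon \{0,\ldots,D\} \to \Z$ with
  $h(0)-h(D) \le \lambda^{L+1}$.  There is a map
  $v \colon \mathcal{H} \to \Z$ with $h(D) \le v(h) \le h(0)$ that
  takes at most $2(L+1)$ values on any family of pairwise
  $s$-interleaved functions.
\end{lem}
\begin{proof}
  Let $M=2\lambda s$.  For $0 \le i \le L$, let $\mu_i(h)$ be the mean
  of $h$ on $W_i=\{iM,\ldots,(i+1)M-1\}$, and let $v_i(h)$ be the
  largest multiple of $\lambda^{L-i}$ not exceeding $\mu_i(h)$.  Then
  $v_i(h) \le h(0)$ for all $i$, and $v_L(h) \ge h(D)$.  The
  \emph{level} of $h$ is the least $i$ with $v_i(h) \ge h(D)$.  We set
  $v(h)=v_i(h)$ for this $i$.

  If $h$ has level $i$ then it varies by at most $\lambda^{L+1-i}$ on
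  $W_i$.  For $i=0$ this is the hypothesis.  For $i>0$ it follows from
  \[ h(iM) \le \mu_{i-1}(h) < v_{i-1}(h)+\lambda^{L+1-i}
    < h(D)+\lambda^{L+1-i}. \]

  Let $h$ and $h'$ be $s$-interleaved and of level $i$, and write
  $W_i=\{a,\ldots,b\}$.  Comparing $h(j+s)$ with $h'(j)$ for
  $a \le j \le b-s$ leaves $s$ terms of each of the following sums
  unmatched, so
  \[ \sum_{j \in W_i} h(j) - \sum_{j \in W_i} h'(j)
    \le s\bigl(h(a)-h'(b)\bigr). \]
  Since $b \ge a+s$, we have $h(b) \le h'(a)$.  Therefore
  \[ h(a)-h'(b) \le \bigl(h(a)-h(b)\bigr)+\bigl(h'(a)-h'(b)\bigr)
    \le 2\lambda^{L+1-i}. \]
  Dividing by $M$ and using symmetry, we get
  $|\mu_i(h)-\mu_i(h')| \le \lambda^{L-i}$.  So $v$ takes at most two
  values on the members of level $i$ of a pairwise $s$-interleaved
  family.
\end{proof}

\section{Greedy Geodesics and Cuts}
\label{sec:cuts}

Fix a total order on the vertices of $X$ and positive integers $s$ and
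$L$.  We define the following constants.
\begin{equation}
  \label{eq:constants}
  \begin{aligned}
    n &= 2^{\Delta^2+1}+1, &\qquad
    A &= 4\Delta(\Delta+1)(n+\Delta)(L+1), \\
    \lambda &= \bigl\lceil (As)^{1/L} \bigr\rceil, &
    D &= 2(L+1)\lambda s, \\
    H &= (n+\Delta)D, &
    J &= (\Delta+1)H.
  \end{aligned}
\end{equation}
They are chosen so that $D \ge 2s$ and
\begin{equation}
  \label{eq:range}
  2\Delta J = A\lambda s \le \lambda^{L+1}.
\end{equation}

Throughout this section we also fix a vertex $p$ and an integer
$T \ge 1$.  We abbreviate $C_j(p,y)$ to $C_j(y)$ and set
\[ Y = \{ y \in X : d(p,y) \ge T+4\Delta J \}. \]

\begin{lem}
  \label{lem:extend}
  Let $y \in Y$ and $0 \le j \le J$.  If $u \in C_j(y)$ and
  $d(p,u)<T$, then $u$ has a neighbour $u' \in C_j(y)$ with
  $d(p,u')=d(p,u)+1$.
\end{lem}
\begin{proof}
  We have $d(u,y)>4\Delta J$.  By Proposition~\ref{prop:core}, with $u$
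  as base vertex, $C_j(u,y)$ contains a vertex other than $u$.  It
  therefore contains a neighbour $u'$ of $u$.  For $z \in B_j(y)$ we
  have $u \in I(p,z)$ and $u' \in I(u,z)$.  By \eqref{eq:between},
  $u' \in I(p,z)$ and $u \in I(p,u')$.
\end{proof}

For $y \in Y$ and $0 \le j \le J$, the \emph{greedy geodesic}
$\gamma^y_j \colon \{0,\ldots,T\} \to C_j(y)$ is defined by
$\gamma^y_j(0)=p$ and the following rule: $\gamma^y_j(t+1)$ is the
least neighbour of $\gamma^y_j(t)$ that lies in $C_j(y)$ and is at
distance $t+1$ from $p$.  It exists by Lemma~\ref{lem:extend}.

\begin{lem}
  \label{lem:compare}
  Let $y,y' \in Y$ and $0 \le j,j' \le J$, and suppose that
  $C_{j'}(y') \subseteq C_j(y)$.  Then $\gamma^y_j$ and
  $\gamma^{y'}_{j'}$ agree on $[0,t]$ if and only if
  $\gamma^y_j(t) \in C_{j'}(y')$.
\end{lem}
\begin{proof}
  The forward implication is clear.  If $\gamma^y_j(t) \in C_{j'}(y')$
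  then all earlier vertices of $\gamma^y_j$ lie in $C_{j'}(y')$.  At
  each of the first $t$ steps, the least candidate in the larger core
  thus lies in the smaller core and is the least candidate there too.
\end{proof}

As the radius grows, the greedy geodesics might branch off one after
another at later and later times.  The following lemma shows that this
cannot go on for long.

\begin{lem}
  \label{lem:comb}
  Let $y \in Y$ and let $0 \le a_0<a_1<\cdots<a_n \le J$.  At least one
  of the following holds.
  \begin{enumerate}
  \item $\gamma^y_{a_i}(T) \in C_{a_{i+1}}(y)$ for some $i \le n-1$.
  \item $\gamma^y_{a_i}(\theta) \in C_{a_{i+1}}(y) \setminus
    C_{a_{i+2}}(y)$ for some $i \le n-2$ and some time $\theta$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Write $\gamma_i=\gamma^y_{a_i}$ and suppose that neither holds.  For
  $0 \le i<n$, let $b_i \ge 1$ be the first time at which $\gamma_i$
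  lies outside $C_{a_{i+1}}(y)$.  By Lemma~\ref{lem:compare}, this is
  the first time at which $\gamma_i$ and $\gamma_{i+1}$ differ.  If
  $b_{i+1}<b_i$ then (2) holds with $\theta=b_{i+1}$.  So
  $b_0 \le b_1 \le \cdots \le b_{n-1}$, and hence $\gamma_i$ agrees
  with $\gamma_n$ on $[0,b_i-1]$.

  Let $m=\gamma_n(T)$ and $u_i=\gamma_i(b_i)$.  Since $u_i$ is adjacent
  to $\gamma_n(b_i-1)$, we have $d(u_i,m) \le T-b_i+2$.  Define
  \[ S_i = \{ w \in B_2(m) : u_i \in I(p,w) \}. \]
  We claim that, for every vertex $z$ with $m \in I(p,z)$,
  \begin{equation}
    \label{eq:detect}
    u_i \in I(p,z) \quad\Longleftrightarrow\quad
    S_i \cap I(p,z) \ne \emptyset.  \end{equation}
  The reverse implication follows from \eqref{eq:between}.  For the
  forward implication, we have $d(m,z)=d(p,z)-T$ and
  $d(u_i,z)=d(p,z)-b_i$, so $e(z,m,u_i) \le 2$.
  Lemma~\ref{lem:meet}, with $z$ as base vertex, gives
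  $w \in I(z,u_i)$ with $d(m,w) \le 2$.  By \eqref{eq:between},
  $w \in S_i \cap I(p,z)$.

  Since $u_i \notin C_{a_{i+1}}(y)$, there is
  $z_i \in B_{a_{i+1}}(y)$ with $u_i \notin I(p,z_i)$.  The vertex $m$
  and the vertices $u_l$ with $l>i$ lie in $C_{a_{i+1}}(y)$ and hence
  in $I(p,z_i)$.  By \eqref{eq:detect}, $S_l \ne S_i$ for $l>i$.  So
  $S_0,\ldots,S_{n-1}$ are $n$ distinct subsets of $B_2(m)$.  This is
  impossible, as $|B_2(m)| \le \Delta^2+1$.
\end{proof}

We can now describe one move of the base vertex.  We call the map
$\kappa$ below a \emph{cut}.

\begin{thm}
  \label{thm:cut}
  Let $0 \le k \le \Delta$.  There is a map $\kappa \colon Y \to X$
  with the following properties.
  \begin{enumerate}
  \item For each $y \in Y$, we have $\kappa(y) \in C_{kH}(y)$ and
    $d(p,\kappa(y)) \le T$.
  \item If $d(p,\kappa(y))<T$ then $\kappa(y) \notin C_{(k+1)H}(y)$.
  \item On each subset of $Y$ of diameter at most $s$, the map $\kappa$
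    takes at most $n\Delta^2(2L+3)$ values.
  \end{enumerate}
\end{thm}
\begin{proof}
  Let $a_i=kH+iD$ for $0 \le i \le n+\Delta$, so that
  $a_{n+\Delta}=(k+1)H \le J$.  For each $y \in Y$ we apply
  Lemma~\ref{lem:comb} to $a_0,\ldots,a_n$.  We will define $\kappa(y)$
  together with a \emph{type} and an initial segment of a greedy
  geodesic, called the \emph{trunk} of $y$.

  \medskip\noindent\emph{Case I. Alternative (1) of
    Lemma~\ref{lem:comb} holds.}  Choose such an $i$.  The type of $y$
  is $i$, its trunk is all of $\gamma^y_{a_i}$, and
  $\kappa(y)=\gamma^y_{a_i}(T)$.  Properties (1) and (2) hold.

  \medskip\noindent\emph{Case II. Alternative (1) fails.}  Choose $i$
  and $\theta$ as in alternative (2).  The trunk of $y$ is the
  restriction $\gamma$ of $\gamma^y_{a_i}$ to $[0,\theta]$.  Jumps,
  priorities and clocks refer to $\gamma$.

  For $a_n \le j \le a_{n+\Delta}$ we have
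  $C_j(y) \subseteq C_{a_{i+2}}(y)$, so $\gamma(\theta) \notin C_j(y)$.
  Let $\tau_y(j) \in [1,\theta]$ be the first time at which $\gamma$
  lies outside $C_j(y)$.  The function $\tau_y$ is nonincreasing.  Put
  $t_0=\tau_y(a_{n+\Delta})$.  There is a vertex $z \in B_J(y)$ such
  that $\gamma(t_0-1) \in I(p,z)$ and $\gamma(t_0) \notin I(p,z)$.
  This vertex jumps at time $t_0$.  Since $\gamma$ lies in $I(p,y)$,
  \eqref{eq:monotone} gives
  \begin{equation}
    \label{eq:fewjumps}
    e_z(\theta) \le e(p,y,z) \le 2J.
  \end{equation}

  For $0 \le q \le \Delta$, let $\rho_q$ be the least priority of a
  time in $[t_0,\tau_y(a_{n+q})]$.  These intervals are nonempty and
  shrink as $q$ grows, so
  $1 \le \rho_0 \le \cdots \le \rho_\Delta \le \Delta$.  Hence we may
  choose $q<\Delta$ with $\rho_q=\rho_{q+1}$.  Call this common value
  $\rho$.  The type of $y$ is $(i,q,\rho)$.  Define a nonincreasing
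  function $h_y$ by
  \[ h_y(j) = \varphi_\rho\bigl(\tau_y(a_{n+q}+j)\bigr),
    \qquad 0 \le j \le D. \]
  Since $\rho_q=\rho$, Lemma~\ref{lem:clock} applies on
  $[t_0,\tau_y(a_{n+q})]$.  With \eqref{eq:fewjumps} and
  \eqref{eq:range}, it gives
  \[ h_y(0)-h_y(D) \le h_y(0)-\varphi_\rho(t_0) \le 2\Delta J
    \le \lambda^{L+1}. \]
  So the integer $v(h_y)$ of Lemma~\ref{lem:round} is defined.  Since
  $\rho_{q+1}=\rho$, there is a time of priority $\rho$ in
  $[t_0,\tau_y(a_{n+q+1})]$.  Therefore
  \[ \varphi_\rho(t_0-1) < h_y(D) \le v(h_y) \le h_y(0)
    \le \varphi_\rho(\theta). \]
  It follows that there is a first time $t$ with
  $\varphi_\rho(t)=v(h_y)$, and that $t_0 \le t \le \theta$.  We set
  $\kappa(y)=\gamma(t)$.  This vertex lies in
  $C_{a_i}(y) \subseteq C_{kH}(y)$.  It lies outside $C_{(k+1)H}(y)$
  because $t \ge t_0$.  So properties (1) and (2) hold.

  \medskip
  It remains to prove (3).  Let $S \subseteq Y$ be a nonempty set of
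  diameter at most $s$ whose elements all have the same type, and let
  $i$ be the index occurring in that type.  Fix $y_0 \in S$.  For
  $y \in S$, \eqref{eq:interleave} and $D \ge 2s$ give
  \[ C_{a_{i+1}}(y) \subseteq C_{a_i+s}(y_0) \subseteq C_{a_i}(y). \]
  In both cases the trunk of $y$ is an initial segment of
  $\gamma^y_{a_i}$ ending in $C_{a_{i+1}}(y)$.  By
  Lemma~\ref{lem:compare}, it is an initial segment of
  $\gamma_*=\gamma^{y_0}_{a_i+s}$.  Thus all trunks of elements of $S$
  lie along the single geodesic $\gamma_*$.

  In Case~I it follows that $\kappa(y)=\gamma_*(T)$ for all $y \in S$.
  In Case~II it follows that the clocks of the trunks are restrictions
  of the clocks of $\gamma_*$, and that $\tau_y(j)$ is the first time
  at which $\gamma_*$ lies outside $C_j(y)$.  For $y,y' \in S$ we have
  $C_{j+s}(y) \subseteq C_j(y')$, so $\tau_y(j+s) \le \tau_{y'}(j)$
  whenever both sides are defined.  Hence the functions $h_y$ with
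  $y \in S$ are pairwise $s$-interleaved.  By Lemma~\ref{lem:round},
  $v(h_y)$ takes at most $2(L+1)$ values on $S$.  Together with
  $\gamma_*$ and $\rho$, this value determines $\kappa(y)$.

  There are at most $n$ types in Case~I and at most $n\Delta^2$ types
  in Case~II.  So $\kappa$ takes at most
  $n+2(L+1)n\Delta^2 \le n\Delta^2(2L+3)$ values on any subset of $Y$
  of diameter at most $s$.
\end{proof}

\section{Asymptotic Dimension of Meshed Graphs}
\label{sec:asdim}

\begin{thm}
  \label{thm:main}
  Let $X$ be a meshed graph in which every vertex has degree at most
  $\Delta$, where $\Delta \ge 2$.  Let $L$ be a positive integer and
  put
  \[ N = 2\bigl(n\Delta^2(2L+3)\bigr)^{\Delta+1},
    \qquad\text{where $n=2^{\Delta^2+1}+1$.} \]
  There is a constant $C$, depending only on $\Delta$ and $L$, such
  that for every positive integer $s$ there is a map
  $g \colon X \to X$ with the following properties.
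  \begin{enumerate}
  \item $d(y,g(y)) \le Cs^{1+1/L}$ for all $y \in X$.
  \item $|g(S)| \le N$ for every $S \subseteq X$ of diameter at most
    $s$.
  \end{enumerate}
\end{thm}
\begin{proof}
  We use the constants \eqref{eq:constants}.  For each vertex $p$, each
  $T \ge 1$ and each $0 \le k \le \Delta$, fix a cut $\kappa_{p,T,k}$
  as in Theorem~\ref{thm:cut}.  Fix also a base vertex $o$.

  Let $y \in X$.  Let $R(y)$ be the largest nonnegative multiple of $s$
  not exceeding $d(o,y)-4\Delta J$, or $0$ if there is none.  We define
  vertices $p_0,p_1,\ldots$ of $I(o,y)$ with $d(o,p_k) \le R(y)$,
  beginning with $p_0=o$.  If $d(o,p_k)=R(y)$ then we stop and set
  $g(y)=p_k$.  Otherwise, provided that $k \le \Delta$, let
  \[ T_k = R(y)-d(o,p_k) \qquad\text{and}\qquad
    p_{k+1} = \kappa_{p_k,T_k,k}(y). \]
  This makes sense because
  $d(p_k,y)=d(o,y)-d(o,p_k) \ge T_k+4\Delta J$.  By
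  Theorem~\ref{thm:cut}(1), we have $p_{k+1} \in I(p_k,y)$ and
  $d(p_k,p_{k+1}) \le T_k$.  Hence $p_{k+1} \in I(o,y)$ and
  \[ d(o,p_{k+1})=d(o,p_k)+d(p_k,p_{k+1}) \le R(y). \]

  We claim that the process stops at $p_{\Delta+1}$ or earlier.  If
  not, then $d(p_k,p_{k+1})<T_k$ for $0 \le k \le \Delta$.  By
  Theorem~\ref{thm:cut}(2), there are vertices
  $z_k \in B_{(k+1)H}(y)$ such that
  \[ e(p_k,p_{k+1},z_k)>0. \]
  For $k<l \le \Delta$ we have $z_k \in B_{lH}(y)$ and
  $p_{l+1} \in C_{lH}(p_l,y)$, so
  \[ e(p_l,p_{l+1},z_k)=0. \]
  Let $\gamma$ be a geodesic from $o$ to $p_{\Delta+1}$ passing through
  each $p_k$, necessarily at time $t_k=d(o,p_k)$.  By
  \eqref{eq:increment}, the vertex $z_k$ jumps at some time in
  $(t_k,t_{k+1}]$ and at no later time.  So the record
  $\Pi(t_{\Delta+1})$ has an entry in each of $\Delta+1$ disjoint
  intervals.  This contradicts Lemma~\ref{lem:record} and proves the
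  claim.

  Thus $g$ is defined on all of $X$.  Since $g(y) \in I(o,y)$,
  \[ d(y,g(y)) = d(o,y)-R(y) \le 4\Delta J+s. \]
  Now $J$ is a constant multiple of $\lambda s$ and
  $\lambda \le 2(As)^{1/L}$.  This proves (1).

  Let $S$ have diameter at most $s$.  The function $R$ takes at most
  two values on $S$.  The elements of $S$ that have the same $R$ and
  the same $p_0,\ldots,p_k$ either all stop or all use the same cut to
  define $p_{k+1}$.  By Theorem~\ref{thm:cut}(3), they give at most
  $n\Delta^2(2L+3)$ different vertices $p_{k+1}$.  At most $\Delta+1$
  cuts are used in succession, so $|g(S)| \le N$.
\end{proof}

The nonempty fibres of $g$ partition $X$ into sets of diameter at most
$2Cs^{1+1/L}$, and a set of diameter at most $s$ meets at most $N$ of
them.  Taking $L \ge 1/\varepsilon$ gives the first assertion of
Theorem~\ref{mthm:control}.

\begin{cor}
  \label{cor:asdim}
  Let $X$ be a meshed graph, for instance a weakly modular graph, in
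  which every vertex has degree at most $\Delta$, where
  $\Delta \ge 2$.  Then $\asdim X<2^{5\Delta^3}$.
\end{cor}
\begin{proof}
  Weakly modular graphs are meshed by Proposition~\ref{prop:wm}.  Take
  $L=1$ in Theorem~\ref{thm:main}.  Then
  $\asdim X<N=2(5n\Delta^2)^{\Delta+1}$.  Since
  $n \le 2^{\Delta^2+2}$ and $5\Delta^2 \le 2^{\Delta^2+1}$, we have
  $\log_2 N \le 1+(2\Delta^2+3)(\Delta+1) \le 5\Delta^3$.
\end{proof}

The \emph{Hilbert space compression} of a graph $X$ is the supremum of
the $\alpha \in [0,1]$ for which there is a Lipschitz map $F$ from $X$
to a Hilbert space with $\|F(y)-F(y')\| \ge d(y,y')^\alpha$ whenever
$d(y,y')$ is sufficiently large \cite{GK}.  The passage from covers to
embeddings in the next proof is standard.

\begin{cor}
  \label{cor:compression}
  Every meshed graph $X$ of bounded degree has Hilbert space
  compression $1$.
\end{cor}
\begin{proof}
  Fix $L$ and a vertex $o$.  For $k \ge 1$, let $g_k$ be the map of
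  Theorem~\ref{thm:main} with $s=2^k$.  Define
  $\xi_k \colon X \to \ell^2(X)$ by
  \[ \xi_k(y)(x) = \max\bigl\{0,\ 2^{k-1}-d(y,g_k^{-1}(x))\bigr\}, \]
  where the distance to the empty set is infinite.  Each coordinate is
  a $1$-Lipschitz function of $y$.  The support of $\xi_k(y)$ lies in
  $g_k(B_{2^{k-1}}(y))$ and so has at most $N$ elements.  Hence $\xi_k$
  is $\sqrt{2N}$-Lipschitz, and the map
  \[ F(y) = \bigl( k^{-1}(\xi_k(y)-\xi_k(o)) \bigr)_{k \ge 1} \]
  to the Hilbert sum of countably many copies of $\ell^2(X)$ is well
  defined and Lipschitz.

  If $d(y,y')>(2C+1)2^{k(1+1/L)}$ then $\xi_k(y)$ and $\xi_k(y')$ have
  disjoint supports.  Since $\xi_k(y)(g_k(y))=2^{k-1}$, we get
  $\|F(y)-F(y')\| \ge 2^{k-1}/k$.  Choosing the largest such $k$ shows
  that every $\alpha<L/(L+1)$ is admissible.  As $L$ was arbitrary, the
  compression is $1$.
\end{proof}

\subsection{Groups Acting on Meshed Graphs}

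\begin{thm}
  \label{thm:groups}
  Let $G$ be a finitely generated group acting by automorphisms, with
  finite vertex stabilizers, on a meshed graph $X$ of bounded degree.
  Then $\asdim G \le \asdim X<\infty$.  If the action is cocompact then
  $G$ has Hilbert space compression $1$.
\end{thm}
\begin{proof}
  Balls of $X$ and vertex stabilizers are finite, so an orbit map
  $G \to X$ is a coarse embedding.  It is a quasi-isometry if the
  action is cocompact.  Asymptotic dimension is monotone under coarse
  embeddings \cite{BD} and compression is invariant under
  quasi-isometries \cite{GK}.  Apply Corollaries~\ref{cor:asdim}
  and~\ref{cor:compression}.
\end{proof}

Such a group therefore satisfies the coarse Baum--Connes conjecture
\cite{Yu}, has Property~A \cite{HR} and satisfies the Novikov
conjecture \cite{Higson}.

A graph is \emph{locally weakly modular} if it satisfies the triangle
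and quadrangle conditions for $k=2$.  Its \emph{triangle-square
  complex} is obtained by attaching a $2$-cell to each triangle and to
each induced $4$-cycle.

\begin{thm}[{Chalopin, Chepoi, Hirai and Osajda
    \cite[Chapter~3]{CCHO}}]
  \label{thm:local}
  The universal cover of the triangle-square complex of a locally
  weakly modular graph has weakly modular $1$-skeleton.
\end{thm}

\begin{cor}
  \label{cor:examples}
  The following groups have finite asymptotic dimension and Hilbert
  space compression $1$.
  \begin{enumerate}
  \item Fundamental groups of triangle-square complexes of finite
    locally weakly modular graphs.
  \item Quadric, systolic, weakly systolic and Helly groups.
  \item Groups with finite graphical $C(6)$ or $C(4)$--$T(4)$
    presentations.
  \item Garside groups with finitely many simple elements, and Artin
    groups of type FC or of large type.
  \end{enumerate}
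\end{cor}
\begin{proof}
  By Theorem~\ref{thm:groups}, it is enough to know that each of these
  groups acts properly and cocompactly on a locally finite weakly
  modular graph.  For (1) this is Theorem~\ref{thm:local}.  For (2),
  the $1$-skeleta of quadric complexes are hereditary modular
  \cite{HodaQuadric}, and modular graphs, Helly graphs and the
  $1$-skeleta of weakly systolic complexes, including systolic ones,
  are weakly modular \cite{CCHO}.  The groups in (3) are systolic
  \cite{OP} and Helly \cite{CCGHO}, respectively.  In (4), Garside
  groups and Artin groups of type FC are Helly \cite{HuangOsajdaHelly}
  and Artin groups of large type are systolic
  \cite{HuangOsajdaSystolic}.
\end{proof}

Item (3) is the part of \cite[Question~5.3]{BCGO} that concerns
asymptotic dimension.

\end{document}
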